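\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumptions}[theorem]{Assumptions}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\XX}{\mathscr X}
\newcommand{\YY}{\mathscr Y}
\newcommand{\VV}{\mathscr V}
\newcommand{\HH}{\mathscr H}
\newcommand{\FF}{\mathscr F}
\newcommand{\PP}{\mathscr P}
\newcommand{\CC}{\mathscr C}
\newcommand{\BB}{\mathscr B}
\newcommand{\KK}{\mathscr K}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\res}{res}
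\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Top Galois cohomology group]{Top Galois cohomology group of function fields over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a finitely generated field of transcendence degree $d\geq1$ over $\Q$ and $\ell$ a prime. We prove that an element of $H^{d+2}(F,\mu_\ell^{\otimes(d+2)})$ is a symbol if and only if it is one over the henselization at every non-trivial real valuation. No roots of unity are assumed, and $F$ may have orderings. Finitely many elements which vanish over all real closures have $d+1$ slots in common. This holds modulo every integer $n$, outside a special case of Grunwald--Wang type. If $F$ is formally real, the symbol length of $H^{d+2}(F,\Z/2)$ is exactly $2$ for $d=1$ and grows exponentially with $d$.
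\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field of characteristic zero and $n\geq2$ an integer. We write $(a)\in H^1(F,\mu_n)$ for the Kummer class of $a\in F^*$. A {\it symbol} in $H^i(F,\mu_n^{\otimes i})$ is a product $(a_1)\cdots(a_i)$, and the $a_j$ are its {\it slots}. Symbols generate this group, by the norm residue theorem (\cite{V}). Its {\it symbol length} is the least $m$ such that all its elements are sums of $m$ symbols.

Suppose that $F$ is finitely generated of transcendence degree $d$ over $\Q$. The highest degree in which the cohomology of $F$ is not detected by its orderings is $d+2$. For $d=0$, Lenstra (\cite{Le}) proved that $K_2(F)$ consists of symbols. For $d=1$, Suresh (\cite{Su2}) proved that $H^3(F,\mu_n^{\otimes3})$ consists of symbols under three hypotheses: $n$ is prime, the ground number field contains $\mu_n$, and this field is totally imaginary if $n=2$. He had shown earlier (\cite{Su1}) that finitely many elements of $H^3(F,\Z/2)$ have one slot in common.

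There are parallel results for curves over other fields. For $p$-adic fields and global fields of positive characteristic they are due to Parimala and Suresh (\cite{PS1}, \cite{PS2}, \cite{Su2}). For $n=2$ and higher local fields see Daans (\cite{Da}). Gosavi (\cite{Go}) treated $H^3(F,\mu_n^{\otimes2})$ without roots of unity, for curves over local fields and $n$ prime to the residue characteristic.

We extend the theorem of Suresh over number fields to every dimension, without roots of unity, to composite $n$, and to fields with orderings. Call a cohomology class {\it indefinite} if it vanishes over every real closure of $F$. In positive degree this is automatic if $n$ is odd or $F$ has no orderings. Our first result is the following (see \ref{common}).

\begin{theorem}\label{A}
Let $F$ be finitely generated of transcendence degree $d\geq1$ over $\Q$. Let $2^e$ be the largest power of $2$ dividing $n$, and suppose that $F(\mu_{2^e})/F$ is cyclic. Let $\zeta_1,\dots,\zeta_t\in H^{d+2}(F,\mu_n^{\otimes(d+2)})$ be indefinite. Then there exist $a_0,\dots,a_d,f_1,\dots,f_t\in F^*$ such that
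$$\zeta_i=(a_0)\cdots(a_d)\cdot(f_i)\qquad\text{for all } i.$$
\end{theorem}

The hypothesis on $n$ holds if $8\nmid n$ or $\sqrt{-1}\in F$. We prove the corresponding statement for every Tate twist.

Classes which are not indefinite need not be symbols, and signs alone do not decide the question. For example, $(-1)^3+(2)(5)(t)\in H^3(\Q(t),\Z/2)$ agrees with a symbol over all real closures, but is not a symbol (see \ref{curves}). A valuation is {\it real} if its residue field is formally real. The next theorem (see \ref{real}) covers every prime $n$, with no hypothesis on $F$.

\begin{theorem}\label{B}
Let $F$ be finitely generated of transcendence degree $d\geq1$ over $\Q$, and suppose that $4\nmid n$. An element of $H^{d+2}(F,\mu_n^{\otimes(d+2)})$ is a symbol if and only if it is a symbol over the henselization of $F$ at every non-trivial real valuation.
\end{theorem}

For symbol lengths we obtain the following (see \ref{nonreal}, \ref{curves}, \ref{length}).

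\begin{cor}
Let $F$ be as above.
\begin{enumerate}
\item If $F$ has no orderings, then $H^{d+2}(F,\mu_n^{\otimes(d+2)})$ has symbol length at most $2$ for every $n$. It consists of symbols if $n$ is as in (\ref{A}).
\item If $F$ is formally real, then the symbol length of $H^{d+2}(F,\Z/2)$ lies between $2^d/\log_2(2^d+1)$ and $2^{d+1}$. For $d=1$ it is exactly $2$.
\end{enumerate}
\end{cor}

Two questions about powers of $2$ are left open. We do not know whether the cyclicity hypothesis in (\ref{A}) is needed, or whether (\ref{B}) holds for $4\mid n$.

The plan of the proof comes from \cite{PS1} and \cite{Su2}: one constructs a symbol $\alpha$ of degree $d+1$ which divides a given class $\zeta$ locally, and proves a local global principle for divisibility by $\alpha$. Those papers work on regular models, which are not available in general. We construct $\alpha$ on a compact space of valuations, by means of a barycentric subdivision (\ref{primitive}). We prove divisibility (\ref{divisibility}) on the quotient of a Galois alteration. The last slot is chosen to have a single zero on each one-dimensional stratum, where reciprocity then controls it. Jannsen's Hasse principle (\cite{J}) reduces the required identity to the completions of the ground field.

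The main difficulty lies at the primes dividing $n$. There we bound the rank of a cohomology group by a weight argument at an auxiliary prime, of the kind used in \cite{J} and \cite{KS}. A theorem of Berkovich transfers the bound to the residue characteristic, and a deformation argument makes it integral (\ref{local}). Finally, since $\alpha$ can be chosen over $F$ for classes defined over $F(\mu_n)$, corestriction removes the roots of unity.

\section{Preliminaries}

We fix $d\geq1$ and write $\Z/n(j)=\mu_n^{\otimes j}$. For a field or scheme $X$ of characteristic zero put
$$H(X,n)=H^{d+2}(X,\Z/n(d+1)),\qquad H(X)=H^{d+2}(X,\Q/\Z(d+1)).$$
The group $H(X)$ is divisible if $\cd X\leq d+2$. If $X$ is a field, then $H(X,n)\to H(X)$ is injective by the norm residue theorem. The value group and residue field of a valuation $w$ are denoted by $\Gamma_w$ and $\kappa(w)$. We use the following three theorems.

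\begin{theorem}[{\cite[Theorem 0.1]{J}}]\label{jannsen}
Let $F$ be a function field in $d$ variables over a number field $K$ which is algebraically closed in $F$. For a place $v$ of $K$, let $F_v$ be the field of fractions of $F\otimes_KK_v$. Then $H(F,n)$ maps injectively into $\bigoplus_vH(F_v,n)$.
\end{theorem}

\begin{theorem}[{\cite[\S\S7, 9]{Sch}}]\label{scheiderer}
Let $E$ be a field of characteristic zero and $M$ a finite Galois module. If $i>\cd E(\sqrt{-1})$, then every indefinite element of $H^i(E,M)$ is zero.
\end{theorem}

In particular an indefinite element of $H(F,n)$ vanishes over $F_v$ for archimedean $v$.

\begin{theorem}[{\cite[\S1]{B2}}]\label{berkovich}
Let $V$ be a separated scheme of finite type over a $p$-adic field $k$, with absolute Galois group $G_k$, and let $\bar V=V\otimes_k\bar k$. For every prime $\ell$, including $\ell=p$, we have $H^i_c(\bar V,\Q_\ell)^{G_k}\simeq H^i_c(|V^{\rm an}|,\Q_\ell)$. In particular the dimension of this space is independent of $\ell$.
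\end{theorem}

Let $k$ be a $p$-adic field and $E$ a function field in $d$ variables over $k$. A {\it full valuation} of $E$ is a valuation $w:E^*\to\R$ of rational rank $d+1$ which extends that of $k$, with $w(p)=1$. If $1,w(t_1),\dots,w(t_d)$ are linearly independent over $\Q$, then $E$ is finite over $k(t_1,\dots,t_d)$. Hence $\Gamma_w$ is free of rank $d+1$ and $\kappa(w)$ is finite. Let $\hat E_w$ be the completion. We recall the stability theorem (\cite[Theorem 1.1]{Ku}): a valued function field over a defectless field is defectless if Abhyankar's inequality is an equality.

Fix an orientation of each $(d+1)$-dimensional $\Q$-subspace of $\R$. Let $z$ be one of the finitely many extensions of $w$ to a factor $\bar E$ of $E\otimes_k\bar k$. Then $\Gamma_w$ and $\Gamma_z/\Q$ are oriented lattices, of ranks $d+1$ and $d$. Taking determinants in $\Gamma_z/\Q$ gives a homomorphism
$$\rho_z:H^d(\bar E,\Z/n(d))=K^M_d(\bar E)/n\to\Z/n,\qquad (g_1)\cdots(g_d)\mapsto\det(z(g_1),\dots,z(g_d)).$$
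If $V$ is an affine $k$-variety of dimension $d$, or $V=\Spec E$, then Artin vanishing and local duality give
\begin{equation}\label{coinv}
H(V,n)=H^2\bigl(k,H^d(\bar V,\Z/n(d+1))\bigr)=H^d(\bar V,\Z/n(d))_{G_k}.\tag{$*$}
\end{equation}
Thus $\rho_w=\sum_{z\mid w}\rho_z$ induces homomorphisms
$$\inv_w:H(E,n)\to\Z/n,\qquad \inv_w:H(E)\to\Q/\Z.$$
They are compatible with reduction modulo divisors of $n$. By Shapiro's lemma they do not change if $k$ is replaced by $\Q_p$.

\begin{lemma}\label{inv}
The map $\inv_w$ extends canonically to $H(\hat E_w)$. Let $w'$ extend $w$ to a finite extension $E'$.
\begin{enumerate}
\item $\inv_{w'}\circ\res=[\hat E'_{w'}:\hat E_w]\inv_w$.
\item If $\hat E'_{w'}/\hat E_w$ is Galois, then $\inv_w\circ\cores=\inv_{w'}$ on $H(\hat E'_{w'})$.
\item If $\chi\in H^1(\hat E_w,\Q/\Z)$ is unramified and $a_0,\dots,a_d\in E^*$, then
$$\inv_w((a_0)\cdots(a_d)\cdot\chi)=\pm\det(w(a_0),\dots,w(a_d))\,\chi({\rm Frob}_w).$$
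\end{enumerate}
\end{lemma}

\begin{proof}
For $z'\mid z$ we have $\rho_{z'}\circ\res=[\Gamma_{z'}:\Gamma_z]\rho_z$. By the stability theorem this index is the local degree. Summing gives (1) on $H(E)$. The henselization of $E$ is a union of finite extensions of local degree one, and it has the same Galois group as $\hat E_w$. So $\inv_w$ extends to $H(\hat E_w)$, and (1) still holds.

Since $\res\circ\cores$ is the sum of the conjugates, (1) shows that the two sides of (2) agree after multiplication by the degree. As $H(\hat E'_{w'})$ is divisible, they agree.

If $u$ is a unit, then $(u)\cdot\chi=0$, because $\kappa(w)$ is finite. So both sides of (3) are homomorphisms on $\bigwedge^{d+1}\Gamma_w\otimes H^1_{\rm nr}(k,\Q/\Z)$. The second factor is divisible and surjects onto the unramified characters of $\hat E_w$. It is therefore enough to take for $a_0$ a parameter of $k$ and for $a_1,\dots,a_d$ elements $t_i$ as above. For $E=k(t_1,\dots,t_d)$ the formula follows from the definition. In a finite extension both sides are multiplied by the product of the ramification index and the residue degree.
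\end{proof}

If $F$ is finitely generated of transcendence degree $d$ over $\Q$, its full valuations are by definition those of the fields $F_v$, for $v$ finite. Since $F$ is dense in $F_v$, restriction to $F$ does not change the value group, residue field or completion.

We need an analytic description of $\rho_z$. For the trace map and the comparison theorem with compact supports we refer to \cite[\S\S7.1, 7.2]{B1}. Both allow $p\mid n$.

\begin{lemma}\label{analytic}
Let $V$ be a smooth $k$-variety with function field $E$, and regard $z$ as a point of $V_{\C_p}^{\rm an}$. There are a basis of open neighbourhoods $A$ of $z$ and compatible classes $\phi_z\in H^d_c(A,\Z/n)$ such that $\rho_z(\xi)=\Tr(\phi_z\cdot\xi)$ for all $\xi\in H^d(\bar V,\Z/n(d))$. The same classes serve for every dense open subset of $V$.
\end{lemma}

\begin{proof}
Choose $t_1,\dots,t_d\in\bar E$ whose values form a basis of $\Gamma_z/\Q$. By the stability theorem $\bar E$ and $\bar k(t_1,\dots,t_d)$ have the same completion. So $t=(t_1,\dots,t_d)$ is a local isomorphism to $\mathbb G_m^d$ at $z$ (\cite[Theorem 3.4.1]{B1}). The map $(|t_1|,\dots,|t_d|)$ on the analytic torus is proper, and $t(z)$ is the only point of its fibre. Hence $z$ has a basis of neighbourhoods $A$ which are products of open annuli. Let $\phi_z$ be the pull-back of an orientation class of the corresponding open box in $\R_{>0}^d$.

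For $d=1$, the image of $\phi_z\cdot(t_1)$ in $H^2(\mathbb P^1,\mu_n)$ is the class of the line bundle with transition function $t_1^{\pm1}$. Taking products, we get $\Tr(\phi_z\cdot(t_1)\cdots(t_d))=\pm1$. We choose the sign of $\phi_z$ so that the lemma holds for this symbol.

After shrinking $\bar V$ and $A$, we may assume that $\xi=(g_1)\cdots(g_d)$. We may also assume that $g_i=m_i(1+h_i)$, where $m_i$ is a monomial in $t$ over $\bar k$ and $|h_i|\leq\epsilon<1$ on $A$. Replace $h_i$ by $uh_i$, with $u$ in the disc $|u|<1/\epsilon$. The trace commutes with base change, so it gives a section of $\Z/n$ on this disc, which is constant. We may thus take $u=0$, and the lemma follows by multilinearity.
\end{proof}

\begin{lemma}\label{units}
Let $k$ be a $p$-adic field, $n$ a power of a prime $\ell$, and $k'=k(\mu_n)$. Identify $\mu_n$ with $\Z/n$ over $k'$. Let $\chi\in H^1(k,\Z/n)$ be the unramified character with value $1$ on Frobenius. Then there is a unit $c\in k'$ such that one of the following holds:
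\begin{enumerate}
\item $\cores(c)$ and $\chi$ have the same image in $H^1(k,\Z/\ell)$;
\item $\ell=2$, the extension $k'/k$ is not cyclic, and $\cores(c)=2\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be the normalized valuation of $k$ and $Q=\Gal(k^{\rm nr}(\mu_n)/k^{\rm nr})$. Let $m\mid n$. Under local duality, the annihilator in $k^*/k^{*m}$ of the corestrictions of units consists of the elements $a$ which become $m$-th powers in $k^{\rm nr}(\mu_n)$.

Suppose that $Q$ is cyclic, and take $m=\ell$. If such an $a$ is not an $\ell$-th power in $k^{\rm nr}$, then $k^{\rm nr}(\sqrt[\ell]a)$ is the unique subextension of degree $\ell$. It is normal, so $\mu_\ell\subset k^{\rm nr}$, and it is then generated by an $\ell$-th root of a root of unity. By Kummer theory $\ell\mid v(a)$ in either case. This gives (1).

Otherwise $\ell=2$ and $-1\in Q\subset(\Z/n)^*$, so $H^1(Q,\mu_n)$ is killed by $2$. Take $m=n$. Then $a^2$ is an $n$-th power in $k^{\rm nr}$, and $n\mid 2v(a)$. This gives (2).
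\end{proof}

\section{The support of a cohomology class}

Let $F$ be finitely generated of transcendence degree $d$ over $\Q$. We give the set of all valuation rings of $F$ the coarsest topology in which the sets $\{w:w(a)\geq0\}$ are open and closed. It is compact and Hausdorff. Restriction along a finite extension is an open map, since for a Galois extension it is the quotient by a finite group.

Let $F'/F$ be finite and $\zeta\in H(F',n)$. The {\it support} of $\zeta$ on $F$ is the closure of the set of all $w'|_F$, where $w'$ is a full valuation with $\inv_{w'}(\zeta)\neq0$. In this section $\Sigma$ is a finite union of supports.

\begin{lemma}\label{support}
For $w\in\Sigma$ the group $\Gamma_w$ is free of rank $d+1$, and $\kappa(w)$ is finite of bounded order. If $w(t_0),\dots,w(t_d)$ is a basis of $\Gamma_w$, then the same holds at all points of $\Sigma$ near $w$.
\end{lemma}

\begin{proof}
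The class $\zeta$ comes from an affine model $V$ of $F'$ over $\Q$. By (\ref{jannsen}) it has non-zero invariants above only finitely many primes $p$. For each of them, (\ref{coinv}) represents $\zeta$ by an element of $H^d(V_{\bar\Q_p},\Z/n(d))=H^d(V_{\bar\Q},\Z/n(d))$. At each generic point this element is a sum of symbols $(g_1)\cdots(g_d)$ with $g_i$ algebraic over $F$. If $\inv_{w'}(\zeta)\neq0$, then for some $z\mid w'$ and one of these symbols the values of $p,g_1,\dots,g_d$ are independent. Now $z(g_i)$ is a rational combination of the values of the coefficients of the minimal polynomial of $g_i$ over $F$. Hence $\Sigma$ lies in a finite union of closed sets
$$\Sigma(p,x)=\{w: w(p)>0,\text{ and } w(p),w(x_1),\dots,w(x_d)\text{ are independent over }\Z\},$$
with $x_i\in F^*$. It suffices to treat one such set.

Let $w\in\Sigma(p,x)$ and $F_0=\Q(x_1,\dots,x_d)$. The restriction of $w$ to $F_0$ has residue field $\F_p$, and the values of $p,x_1,\dots,x_d$ form a basis of its value group. This proves the first assertion. Let $w_1=w,w_2,\dots$ be its extensions to $F$, with ramification indices $e_i$ and residue degrees $f_i$. By the stability theorem $\sum e_if_i=[F:F_0]$.

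Choose elements whose values form a basis of $\Gamma_{w_i}$, taking the $t_j$ for $i=1$, and an element which generates $\kappa(w_i)$. The relations expressing the values of $p,x_1,\dots,x_d$ in this basis, and the minimal equation of this generator, hold on a neighbourhood $W_i$ of $w_i$ in $\Sigma(p,x)$. Take the $W_i$ disjoint. On $W_i$ the ramification index is at least $e_i$ and the residue degree is at least $f_i$. If $\tilde w$ is near $w$, then $\tilde w|_{F_0}$ extends to a point of every $W_i$. The fundamental inequality forces $\tilde w$ to have ramification index $e_1$. So the $\tilde w(t_j)$ form a basis.
\end{proof}

\begin{prop}\label{primitive}
There exist $a_0,\dots,a_d\in F^*$ and an integer $N>0$ such that, for every $w\in\Sigma$,
\begin{enumerate}
\item $w(a_0),\dots,w(a_d)$ is a basis of $\Gamma_w$;
\item $w(N)>0$ and $0\leq w(a_d)\leq w(N)$.
\end{enumerate}
\end{prop}

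\begin{proof}
Let $N$ be the product of the residue characteristics occurring in $\Sigma$. By (\ref{support}) and compactness, there are $u_1=N,u_2,\dots,u_h\in F^*$ whose values generate $\Gamma_w$ for all $w\in\Sigma$. They embed $\Lambda_w={\rm Hom}(\Gamma_w,\Z)$ in $\Z^h$ as a saturated sublattice. By (\ref{support}) this sublattice is a locally constant function of $w$, so only finitely many occur. For the same reason, conditions (1) and (2) define open and closed subsets of $\Sigma$. It is therefore enough to satisfy them when $w$ is full.

Choose a complete regular fan in $\R^h$ in which every $\Lambda_w\otimes\R$, and the first coordinate hyperplane, is a union of cones. Its barycentric subdivision is regular. The rays of the subdivision are generated by the barycentres of the original cones, a barycentre being the sum of the primitive generators. Let $\varphi_i$ be linear on each cone of the subdivision, equal to $1$ at the barycentres of the cones of dimension $i+1$, and equal to $0$ at the other barycentres.

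For full $w\in\Sigma$, the point $w(u)=(w(u_j))_j$ lies in $\Lambda_w\otimes\R$ and in no smaller rational subspace. Hence it is interior to a cone generated by a basis $\nu_0,\dots,\nu_d$ of $\Lambda_w$, where $\nu_i$ is the barycentre of a cone of dimension $i+1$. So $w(u)=\sum\varphi_i(w(u))\nu_i$, and the numbers $\varphi_i(w(u))$ form the dual basis of $\Gamma_w$. The first coordinates of the $\nu_i$ are non-negative, and that of $\nu_d$ is positive. Thus $0\leq\varphi_d(w(u))\leq w(N)$.

It remains to find $a_i$ with $w(a_i)=\varphi_i(w(u))$. A continuous piecewise linear function is a maximum of minima of its linear pieces. So $\varphi_i$ is obtained from the coordinates by sums, differences and minima. Sums and differences are realized by products and quotients. For large $m$, choose a binary form $P_m$ of degree $m$ over $\Z$ which is irreducible over $\Q$ and modulo each prime dividing $N$. It has no non-trivial zero over $F$ or over any $\kappa(w)$. Then $w(P_{m+1}(a,b)/P_m(a,b))=\min(w(a),w(b))$ for all $a,b\in F^*$ and $w\in\Sigma$.
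\end{proof}

\section{A local global principle over $p$-adic fields}

Let $R$ be the ring of integers of a number field or a $p$-adic field $K$. Let $F$ be a function field in $d$ variables over $K$, in which $K$ is algebraically closed. By a {\it model} of $F$ we mean a regular flat projective $R$-scheme $\YY$, together with
\begin{itemize}
\item a generically free action of a finite group $G$, such that $\XX=\YY/G$ is integral with function field $F$;
\item finitely many $G$-stable regular divisors $D_j$, not necessarily connected, whose sum $D$ has normal crossings.
\end{itemize}
Put $U=(\YY\setminus D)/G$. By de Jong's theorem on Galois alterations (\cite[5.13 and 5.15]{dJ}), there are models for which $U$ maps into any given dense open subset of an integral projective $R$-scheme with function field $F$. Here the $D_j$ are the orbits of the components of a $G$-strict normal crossing divisor. Models are preserved by completion of $R$ and by unramified extension.

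A {\it corner} is the image in $\XX$ of a point lying on $d+1$ of the $D_j$. A {\it wall} is the image of a component of an intersection of $d$ of the $D_j$. Walls are integral curves, and are either vertical or horizontal over $R$. If $D$ contains a closed fibre, then horizontal walls meet this fibre only in corners.

\begin{lemma}\label{dirichlet}
Let $C_1,\dots,C_h\subset\XX$ be integral closed curves whose function fields are global fields. Let $S$ be a finite set of closed points which meets every $C_i$ and contains the singular points of $\bigcup C_i$. Let $L$ be an ample line bundle with a section $\sigma$ having no zero in $S$. Let $N\geq1$ and $f_x\in\OO_{\XX,x}^*$ for $x\in S$. For all large $m$, there is a section $s_*$ of $L^m$ such that
\begin{itemize}
\item $s_*/\sigma^m\equiv f_x$ modulo $\m_x^N$ for $x\in S$;
\item the zero scheme of $s_*$ on each $C_i$ is a single reduced point;
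\item the restriction of $s_*/\sigma^m$ to each $C_i$ is positive at all real places.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a unit $f$ of the semilocal ring at $S$ satisfying the congruences. On the normalization of $C_i$ fix a large modulus supported above $S$. Every narrow ray class contains a prime outside $S$, provided in the function field case that its degree is large. So for large $m$ there is a function $g_i$ on $C_i$, congruent to $1$ for this modulus, such that $fg_i$ is totally positive and the divisor of $fg_i\sigma^m$ is prime. As the modulus is large, these sections glue with $f\sigma^m$ to a section on the union of the $C_i$ and the schemes $\Spec\OO_{\XX,x}/\m_x^N$. It lifts to $\XX$ by Serre vanishing.
\end{proof}

For the rest of this section $k$ is a $p$-adic field with ring of integers $O$, parameter $\pi$, residue field $\F_q$ and inertia group $I_k$. Let $k_r$ be its unramified extension of degree $r$, with ring of integers $O_r$. The next lemma says that a general section sees all of the generic inertia. The idea is that of Borger's generic residual perfection (\cite{Bo}).

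\begin{lemma}\label{inertia}
Let $B$ be an affine space of dimension $b>0$ over $O$, and $j:B'\to B$ the inclusion of a dense open subset of the generic fibre. Let $\FF$ be a lisse $\Q_\lambda$-sheaf on $B'$, with $\lambda\neq p$. There is a dense open subset $\Omega$ of the special fibre with the following property. For large $r$, every $\bar s\in\Omega(\F_{q^r})$ has a lift $s_r\in B(O_r)$ such that each $s\equiv s_r$ modulo $\pi^2$ lies in $B'(k_r)$ and satisfies $\FF_s^{I_k}=(j_*\FF)_{\bar s}$.
\end{lemma}

\begin{proof}
Choose a Galois cover of $B'$, with group $Q$, which trivializes a lattice in $\FF$ modulo $\lambda^2$. Let $W$ be the normalization of $B$ in it. Choose $\Omega$ disjoint from the closure of $B_k\setminus B'$, and so small that the following holds above $\Omega$ for every subgroup $Q'\subset Q$. The scheme $W/Q'$ is regular, its reduced special fibre is smooth, and each component of that fibre has one of three types:
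\begin{enumerate}
\item[(a)] its multiplicity is greater than one;
\item[(b)] its multiplicity is one and it is nowhere \'etale over $\Omega$;
\item[(c)] $W/Q'\to B$ is \'etale along it.
\end{enumerate}
An $O^{\rm nr}$-point of $W/Q'$ cannot meet a component of type (a). The lifts of $\bar s$ modulo $\pi^2$ form an affine space of dimension $b$. Those coming from $O^{\rm nr}$-points through a given geometric point of type (b) lie in a proper affine subspace, which has at most $q^{r(b-1)}$ points over $\F_{q^r}$. The number of geometric points above $\bar s$ is bounded. For large $r$ we can thus choose $s_r$ outside all these subspaces, for all $Q'$.

Let $\Pi$ be the fundamental group of the generic fibre of the strict henselization of $B$ at $\bar s$. Then $(j_*\FF)_{\bar s}=\FF_s^\Pi$, and $s$ gives a map $I_k\to\Pi$. Let $Q'$ be the image of $I_k$ in $Q$. Then $s$ lifts to an $O^{\rm nr}$-point of $W/Q'$, which must meet a component of type (c). Hence the image of $\Pi$ in $Q$ is also $Q'$.

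The kernel $\Pi_1$ of $\Pi\to Q$ acts through a pro-$\lambda$ group, and so through $\Z_\lambda(1)$ by Abhyankar's lemma. The image of $I_k\cap\Pi_1$ in $\Z_\lambda(1)$ is open, as one sees from its action on the roots of $\pi$. An automorphism congruent to $1$ modulo $\lambda^2$ has the same fixed vectors as its non-zero powers. So $\Pi_1$ and $I_k\cap\Pi_1$ have the same invariants, and hence so do $\Pi$ and $I_k$.
\end{proof}

\begin{assumptions}\label{assume}
Suppose that $\mu_n\subset k$ and that we are given
\begin{enumerate}
\item[A1)] a model over $O$ of a function field $E$, with $D$ containing the special fibre;
\item[A2)] a closed subscheme $Z\subset\XX$, finite over $O$ and containing the set $T$ of corners;
\item[A3)] an ample line bundle $L$ on $\XX$, and an integer $m$ which is sufficiently large in terms of $n$, the model, $Z$ and $L$;
\item[A4)] a section $s_*$ of $L^m$ with no zero on $Z$, whose zero scheme on every vertical wall is a single reduced point.
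\end{enumerate}
\end{assumptions}

Fix positive real numbers $\gamma_j$, linearly independent over $\Q$. At a point $x'\in\YY$ above a corner $x$, the equations of the $D_j$ through $x'$ form a regular system of parameters. Let $w_{x'}$ be the monomial valuation with weights $\gamma_j$, rescaled so that $w_{x'}(p)=1$. It is full, the values of these parameters form a basis of its value group, and its residue field is $\kappa(x')$. The construction is $G$-equivariant. So the $w_{x'}$ above $x$ are exactly the extensions of one full valuation $w_x$ of $E$. The stabilizer of $x'$ fixes $w_{x'}$ and surjects onto $\Gal(\kappa(x')/\kappa(x))$. Therefore $\kappa(w_x)=\kappa(x)$.

Let $M=H^0(\XX,\mathcal I_ZL^m)$, and let $B$ be the affine space $s_*+M$ over $O$. Let $\HH\subset\YY\times B$ be the zero scheme of the universal section. Since $\mathcal I_ZL^m$ is globally generated, $\HH$ is empty above $Z$ and is an affine space bundle above the rest of $\YY$. Thus $D\times B+\HH$ has normal crossings. Let $\VV$ be its complement. The projection $g:\VV\to B_k$ is smooth and affine of relative dimension $d$. For $s\in B(O_r)$ let $V_s$ be its fibre, and put $U_s=V_s/G$. This is the affine variety $U_{k_r}\setminus\{s=0\}$.

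Fix a prime $\lambda\neq p$. Let $B'\subset B_k$ be a dense open subset on which $R^dg_!\Q_\lambda$ and the $R^dg_!\Z/\ell$, for primes $\ell\mid n$, are lisse. From now on $r$ is a large prime. In particular each $w_{x'}$ extends uniquely after base change to $k_r$.

\begin{lemma}\label{rank}
There is $s_r\in B(O_r)$ such that every $s\equiv s_r$ modulo $\pi^2$ lies in $B'(k_r)$ and satisfies
$$\dim H^d_c(\bar U_s,\Q_\ell)^{G_{k_r}}\leq|T|\qquad\text{for all primes }\ell.$$
\end{lemma}

\begin{proof}
By (\ref{berkovich}) we may take $\ell=\lambda$. Let $\FF=(R^dg_!\Q_\lambda)^G$ on $B'$. Let $\tilde O$ be the strict henselization of $B$ at the generic point $\eta$ of the special fibre. Let $\tilde k$ be its field of fractions and $I$ the absolute Galois group of $\tilde k$. By Poincar\'e duality and Artin vanishing, the generic stalk $\FF^I$ of $j_*\FF$ on the special fibre is dual to
$$P=H^{d+1}(\VV_{\tilde k},\Q_\lambda(d+1))^G.$$
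Let $Y^{(b)}$ be the disjoint union of the closed fibres of the $b$-fold intersections of the divisors $D_j$ and $\HH$ in $\YY_{\tilde O}$. Absolute purity (\cite[Expos\'e XVI]{ILO}) and proper base change give a spectral sequence
$$E_2^{a,b}=H^a(Y^{(b)},\Q_\lambda(d+1-b))\Longrightarrow H^{a+b}(\VV_{\tilde k},\Q_\lambda(d+1)),$$
in which $d_2$ is the alternating sum of the Gysin maps. It is equivariant for the Galois group of $\kappa(\eta)$. It is also equivariant for $G$, without signs, since $G$ preserves each divisor.

Shrink the set $\Omega$ of (\ref{inertia}) so that $j_*\FF$ and the cohomology sheaves of all these proper families are lisse on it. Let $\Phi$ be a Frobenius element at $\bar s\in\Omega(\F_{q^r})$. For $a>0$, the weights of $\Phi$ on $E_2^{a,d+1-a}$ are at most $a-2a<0$ (\cite[3.3.4]{De}). Hence $\dim P^\Phi$ is at most the dimension of the space of functions $c$ on the finite set $Y^{(d+1)}$ which are invariant under $G$ and $\Phi$ and satisfy $d_2c=0$.

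Suppose that $\bar s$ has a single reduced zero on each vertical wall $C$ over $\F_{q^r}$. A point of $Y^{(d+1)}$ lies either above a corner, or on $\HH$ and above a vertical wall. The points of the second kind above $C$ form one orbit under $G$ and $\Phi$, so $c$ has a single value $c_C$ on them. Take the degree of $d_2c$ on a component of $Y^{(d)}$ above $C$. The points on $\HH$ all occur with the same sign and with positive degree. So a non-zero multiple of $c_C$ is a linear combination of the values of $c$ above corners. Thus $\dim P^\Phi\leq|T|$, and (\ref{inertia}) gives the required lift $s_r$.

It remains to find such an $\bar s$. Near the reduction $\bar s_*$ of $s_*$, the zero schemes on the vertical walls form finite \'etale covers of the special fibre of $B$. Consider the scheme of isomorphisms from these covers to the constant covers given by their fibres at $\bar s_*$. It is smooth and has an $\F_q$-point, so it has a geometrically irreducible component. By the Lang--Weil estimate it has an $\F_{q^r}$-point above $\Omega$. Its image $\bar s$ has the required property, since the zeros of $s_*$ on the walls remain irreducible over $\F_{q^r}$.
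\end{proof}

The next proof uses the semicontinuity of $R^dg_!$ for smooth affine morphisms (cf.\ \cite{Kz}).

\begin{lemma}\label{independent}
Let $s\in B(O_r)\cap B'(k_r)$ and let $\ell\mid n$ be prime. The linear forms $\rho_{w_{x'}}$, for $x'$ above $T$, are linearly independent on $H^d(\bar V_s,\Z/\ell(d))$.
\end{lemma}

\begin{proof}
We first treat one special section. In the semilocal ring of $\YY$ along the inverse image of $Z$, choose equations $t_j$ of the $D_j$. For each $x'$ choose a unit $u_{x'}$ in this ring whose Kummer class modulo $\ell$ is unramified and non-zero in the completion at $w_{x'}$, and is zero in the completions at the other $w_{x''}$. This is possible by the Chinese remainder theorem, because $\hat\OO_{\YY,x'}$ contains the unramified extension of $O$ with residue field $\kappa(x')$. By (\ref{inv}), the product of $(u_{x'})$ and the $d+1$ classes $(t_j)$ with $x'\in D_j$ has non-zero invariant at $w_{x'}$ and zero invariant at the other $w_{x''}$.

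All these functions are units outside $D$ and the zeros of a section $h$ of a power of $L$, where $h$ has no zero on $Z$. As $m$ is large, there is $s_0\in B(O)$ divisible by $h$. The above classes come from $V_{s_0}$. So by (\ref{coinv}) the forms are independent on $H^d(\bar V_{s_0},\Z/\ell(d))$.

Pull back $g$ along $u\mapsto s_0+u(s-s_0)$, obtaining $g':\VV'\to\mathbb A^1_{\C_p}$. Put $\mathscr G=R^dg'_!\Z/\ell$. We have $R^ig'_!\Z/\ell=0$ for $i<d$, and $\VV'$ is smooth and affine of dimension $d+1$. Hence
$$H^0_c(\mathbb A^1,\mathscr G)=H^d_c(\VV',\Z/\ell)=0.$$
So $\mathscr G$ has no sections with finite support. It therefore embeds in the direct image of a constant sheaf under a finite normal cover of $\mathbb A^1$. A disc with finitely many closed points removed is connected. It follows that a section of $\mathscr G^{\rm an}$ on a disc is zero if it vanishes at one point where $\mathscr G$ is lisse.

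Since $s-s_0$ vanishes on $Z$, we have $|(s-s_0)/s_0|<1$ at every $z\mid w_{x'}$. So for small neighbourhoods $A$ as in (\ref{analytic}), the space $\VV'^{\rm an}$ contains $A\times\Delta$, with $\Delta$ an open disc about $0$ of radius greater than $1$. By the comparison theorem, each $\phi_z$ defines a section of $\mathscr G^{\rm an}$ on $\Delta$. By (\ref{analytic}) and Poincar\'e duality, a linear relation among the $\rho_z$ on $V_s$ says that the corresponding combination of these sections vanishes at $u=1$. It then vanishes at $u=0$, so the relation holds on $V_{s_0}$.
\end{proof}

\begin{theorem}\label{local}
Under the assumptions \ref{assume}, for every large prime $r$ there is $s_r\in B(O_r)$ with the following property. Let $s\equiv s_r$ modulo $\pi^2$, and let $\theta\in H(Ek_r,n)$ come from $U_s$. If $\inv_{w_x}(\theta)=0$ for all corners $x$, then $\theta=0$.
\end{theorem}

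\begin{proof}
Take $s_r$ as in (\ref{rank}). We may assume that $n$ is a power of a prime $\ell$. Let
$$\Lambda=H^d(\bar V_s,\Z_\ell(d))_{G\times G_{k_r}}.$$
By Poincar\'e duality and (\ref{rank}), its rank is at most $|T|$. The forms $\sum_{x'\mid x}\rho_{w_{x'}}$ give a map $\Lambda\to\Z_\ell^T$. Since $H^{d+1}(\bar V_s,\Z_\ell)=0$, (\ref{independent}) shows that this map is surjective modulo $\ell$. So it is surjective with finite kernel. Tensoring with $\Q_\ell/\Z_\ell$ and using (\ref{coinv}), we get an isomorphism on the $\ell$-primary part
$$H(V_s)\{\ell\}_G\simeq(\Q_\ell/\Z_\ell)^T,\qquad \xi\mapsto\Bigl(\sum_{x'\mid x}\inv_{w_{x'}}\xi\Bigr)_x=(\inv_{w_x}\cores\xi)_x.$$
Here corestriction is taken at the generic points, and the equality is (\ref{inv})(2).

The group $H(U_s)$ is divisible, because $U_s$ is affine. Write $\theta=|G|\theta_1$ with $\theta_1\in H(U_s)\{\ell\}$, and let $\xi$ be the pull-back of $\theta_1$ to $V_s$. Then $\cores\xi=\theta$. By hypothesis $\xi$ is zero in the $G$-coinvariants, through which corestriction factors. Thus $\theta=0$ in $H(Ek_r)$, and hence in $H(Ek_r,n)$.
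\end{proof}

The following consequence is a form of Kato's Hasse principle in the top degree. See \cite{Ka} for curves and \cite{KS} for coefficients prime to $p$.

\begin{cor}\label{hasse}
Let $E$ be a function field in $d$ variables over a $p$-adic field containing $\mu_n$. An element of $H(E,n)$ whose invariants all vanish is zero.
\end{cor}

\begin{proof}
Choose a model as in A1) such that the class comes from $U$. Apply (\ref{dirichlet}) to the vertical walls, with $S$ containing the corners, and take $Z=S$. By (\ref{local}) the class vanishes over an extension of degree prime to $n$.
\end{proof}

\section{Divisibility of elements in $H^{d+2}$ by symbols in $H^{d+1}$}

Let $F$ be finitely generated of transcendence degree $d$ over $\Q$, and let $K$ be the algebraic closure of $\Q$ in $F$. Models are taken over the ring of integers of $K$.

\begin{lemma}\label{horizontal}
Let $\xi$ be the generic point of a horizontal wall. There are a valuation $y$ of $F$ centred at $\xi$, with lexicographic value group $\Z^d$ and residue field $\kappa(\xi)$, and elements $b_1,\dots,b_d$ whose values form a basis of $\Gamma_y$, with the following property. Every unit on $U$ is the product of a monomial in the $b_i$ and a unit of $\OO_{\XX,\xi}$.
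\end{lemma}

\begin{proof}
Let $\xi'\in\YY$ lie above $\xi$, with stabilizer $G'$. Let $t_1,\dots,t_d$ be equations of the $D_j$ through $\xi'$, in the semilocal ring of the orbit of $\xi'$. Let $y'$ be the lexicographic valuation which they define at $\xi'$, and put $y=y'|_F$. The group $G'$ fixes $y'$.

Let $g\in F^*$. There are a monomial $t^a$ and a unit $u$ at $\xi'$ such that $ut^a/g$ has residue $1$ at $y'$. The fractional ideal $J=(t^a)$ of the semilocal ring is $G$-stable. Choose $h\in J$ congruent to $ut^a$ modulo $\m_{\xi'}J$, and to $0$ modulo $\m_{\xi''}J$ at the other points $\xi''$ of the orbit. Put
$$g_1=|G'|^{-1}\sum_{\tau\in G}\tau h\in F\cap J.$$
The residue of $\tau h/g$ is $1$ for $\tau\in G'$ and $0$ otherwise. So $g_1/g$ has residue $1$, and $g_1/t^a$ is a unit at $\xi'$.

An element of $F$ which is a unit at $\xi'$ is a unit at $\xi$. Taking $y(g)=0$, we get $\kappa(y)=\kappa(\xi)$. Letting $y(g)$ run through a basis of $\Gamma_y$, we get the $b_i$.
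\end{proof}

\begin{theorem}\label{divisibility}
Suppose that $\mu_n\subset K$, and identify $\mu_n$ with $\Z/n$. Let $\zeta\in H(F,n)$ be indefinite and $\alpha=(a_0)\cdots(a_d)$. Suppose that for every full valuation $w$, lying above a place $v$ of $K$, there is a unit $c_w\in\hat F_w$, algebraic and unramified over $K_v$, such that
$$\inv_w(\zeta)=\inv_w(\alpha\cdot(c_w)).$$
Then $\zeta=\alpha\cdot(f)$ for some $f\in F^*$.
\end{theorem}

\begin{proof}
{\it Step 1: the model.} Let $\PP$ be a finite set of finite places of $K$ which contains those dividing $n$ and those with $\zeta\neq0$ over $F_v$. Choose a model such that $D$ contains the fibres above $\PP$, the $a_i$ are units on $U$, and $\zeta$ comes from $U_K$. Call a wall {\it outer} if it is not contained in a fibre above $\PP$.

Let $C$ be an outer wall with generic point $\xi$. The $a_i$ generate a free subgroup of rank at most $d$ in $F^*/\OO_{\XX,\xi}^*$. Choose $b_1,\dots,b_d$ such that each $a_i$ is a monomial in the $b_j$ times a unit at $\xi$. If $C$ is horizontal, choose them as in (\ref{horizontal}). Expanding, and using $(b)(b)=(b)(-1)$, we get
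\begin{equation}\label{expand}
\alpha=(u_C)(b_1)\cdots(b_d)+\alpha_C.\tag{$**$}
\end{equation}
Here $u_C$ is a unit at $\xi$, and $\alpha_C$ is a sum of symbols each having two slots which are units at $\xi$.

Choose a finite set $S$ of closed points which meets every wall and contains the corners and the singular points of the union of the walls. Let it also contain the points of each outer wall at which one of the units in (\ref{expand}) is not a unit.

Let $x$ be a corner above $\PP$. Since $\kappa(w_x)=\kappa(x)$, the unit $c_{w_x}$ comes from $\hat\OO_{\XX,x}$. Choose $f_x\in\OO^*_{\XX,x}$ congruent to it modulo $\m_x^N$. Here $N$ is so large that every element of $1+\m_x^N$ is an $n$-th power in the completion at $w_x$, also after finite extension. For the other points of $S$ put $f_x=1$.

Let $Z$ be the union of the outer walls and the schemes $\Spec\OO_{\XX,x}/\m_x^N$, for $x\in S$. Choose $L$ and $\sigma$ as in (\ref{dirichlet}) and a large multiple $m$ of $2n$. Let $s_*$ be the section given by that lemma for the family of all walls. Denote by $x_C$ its zero on the wall $C$.

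\smallskip
{\it Step 2: the function.} The assumptions \ref{assume} hold over the completion at each $v\in\PP$. Take a large prime $r\nmid n$, and an extension $K_1/K$ of degree $r$ in which all $v\in\PP$ are inert. Put $F_1=FK_1$ and $M=H^0(\XX,\mathcal I_ZL^m)$. By the Chinese remainder theorem there is $s\in s_*+M\otimes\OO_{K_1}$ which satisfies the congruence of (\ref{local}) at each $v\in\PP$.

Since $m$ is even, sections of $L^m$ have signs at real points, and $s$ is positive at the real points of $Z_{K_1}$. Let $h_i$ be sections generating $\mathcal I_ZL^{m/2}$. Add to $s$ a large and sufficiently divisible integer multiple of $\sum h_i^2$. This preserves the congruences. By compactness it makes $s$ positive at all real points of $\XX_{K_1}$, for every real place of $K_1$. Then $f=s/\sigma^m$ is positive at every ordering of $F_1$, by the Artin--Lang theorem. Put
$$\theta=\zeta-\alpha\cdot(f)\in H(F_1,n).$$
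This class is indefinite, so it vanishes at the archimedean places. As $n\mid m$, the class $(f)$ extends to the complement of $\{s=0\}$. At each corner $x$ above $\PP$, the element $f/c_{w_x}$ is an $n$-th power in the completion. So by (\ref{local}), $\theta$ vanishes over $(F_1)_v$ for $v\in\PP$.

\smallskip
{\it Step 3: reciprocity.} Let $C$ be an outer wall. We claim that $u_C(x_C)$ is an $n$-th power in $\kappa(x_C)$. Let $\bar u$ and $\bar f$ be the restrictions of $u_C$ and $s_*/\sigma^m$ to $C$, and put $\beta=(\bar u)(\bar f)\in\Br(\kappa(\xi))$. The class $\beta$ vanishes at the real places. It also vanishes at every finite place other than $x_C$ which is not above $\PP$. Indeed, above $S$ we have $\bar f\equiv1$, and elsewhere $\bar u$ is a unit and the order of $\bar f$ is divisible by $n$.

Places above $\PP$ occur only if $C$ is horizontal. In that case let $\partial_y$ be the iterated residue for the valuation of (\ref{horizontal}). It commutes with extension of the field of constants. By (\ref{expand}), and since $s=s_*$ on $C$, we have $\partial_y(\alpha\cdot(f))=\pm\beta$ after base change to $K_1$. By Step 2, and since $r$ is prime to $n$, the classes $\partial_y\zeta$ and $\pm\beta$ have the same invariants above $\PP$. All other invariants of $\partial_y\zeta$ vanish. So the invariants of $\beta$ above $\PP$ have sum zero.

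In either case the reciprocity law gives $\inv_{x_C}\beta=0$. The order of $\bar f$ at $x_C$ is $1$ modulo $n$, and the claim follows.

\smallskip
{\it Step 4: the other places.} Let $w$ be a full valuation of $F_1$ not above $\PP$, with centre $x$ on $\XX$. Its residue field is finite of characteristic prime to $n$. So a symbol with two unit slots vanishes in the completion. We show that $\alpha\cdot(f)$ vanishes there.

If $x\in S$, then $f$ has residue $1$. If $x$ lies on no wall, then the $w(a_i)$ generate a group of rank at most $d-1$, so $\alpha$ is a sum of symbols with two unit slots. Otherwise $x\in C\setminus S$ for an outer wall $C$. Then $\alpha_C$ vanishes in the completion and $u_C$ is a unit. If $x=x_C$, then $u_C$ is an $n$-th power by Step 3. If $x\neq x_C$, then $f$ is a unit times an $n$-th power.

By (\ref{hasse}), $\theta$ vanishes at all the remaining places of $K_1$. By (\ref{jannsen}), $\theta=0$. Corestriction gives $r\zeta=\alpha\cdot(N_{F_1/F}f)$, and $r$ is invertible modulo $n$.
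\end{proof}

\section{Main theorems}

Let $F$ be finitely generated of transcendence degree $d\geq1$ over $\Q$. The case $j=d+2$ of the following theorem is (\ref{A}).

\begin{theorem}\label{common}
Let $j\in\Z$, and let $\zeta_1,\dots,\zeta_t\in H^{d+2}(F,\Z/n(j))$ be indefinite. There is a symbol $\alpha\in H^{d+1}(F,\Z/n(d+1))$ such that the group
$$\alpha\cdot H^1(F,\Z/n(j-d-1))$$
contains all the $2\zeta_i$. It contains all the $\zeta_i$ if $F(\mu_{2^e})/F$ is cyclic, where $2^e$ is the largest power of $2$ dividing $n$.
\end{theorem}

\begin{proof}
Since $F^*/F^{*n}$ is the product of its primary parts, we may assume that $n$ is a power of a prime $\ell$. Put $F'=F(\mu_n)$. If $\ell$ is odd, then $F'/F$ is cyclic.

Let $M$ be the kernel of the trace map from the induced module ${\rm Ind}_{F'/F}\,\Z/n(j)$ onto $\Z/n(j)$. The boundary of $\zeta_i$ in $H^{d+3}(F,M)$ is indefinite, hence zero by (\ref{scheiderer}). Thus $\zeta_i=\cores\zeta_i'$. Either $F'=F$ or $F'$ has no orderings, so $\zeta_i'$ is indefinite. We identify all Tate twists over $F'$. Let $\Sigma$ be the union of the supports of the $\zeta_i'$ on $F$. Choose $a_0,\dots,a_d\in F^*$ as in (\ref{primitive}) and put $\alpha=(a_0)\cdots(a_d)$.

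We check the hypothesis of (\ref{divisibility}) over $F'$. Let $w'$ be a full valuation of $F'$. If all $\inv_{w'}\zeta_i'$ vanish, take $c_{w'}=1$. Otherwise $w=w'|_F$ lies in $\Sigma$. Put
$$k=\hat F_w\cap\Q_p^{\rm nr}(\mu_n),\qquad k'=k(\mu_n).$$
Then $k$ is a $p$-adic field with residue field $\kappa(w)$, and $\hat F'_{w'}=\hat F_w\otimes_kk'$. In particular $\Gal(k'/k)$ is a subgroup of $\Gal(F'/F)$. Moreover $k'$ is unramified over $\Q_p(\mu_n)$. Let $c\in k'$ be as in (\ref{units}). By (\ref{inv}),
$$\inv_{w'}(\alpha\cdot(c))=\inv_w(\alpha\cdot\cores(c))$$
is a unit of $\Z/n$ in case (1) of (\ref{units}), and is $\pm2$ in case (2). So a power of $c$ serves as $c_{w'}$ for $2\zeta_i'$. If $F'/F$ is cyclic, a power of $c$ serves for $\zeta_i'$ itself.

By (\ref{divisibility}), $2\zeta_i'$, respectively $\zeta_i'$, is of the form $\alpha\cdot(f_i')$ with $f_i'\in F'^*$. Since $\alpha$ is defined over $F$, the projection formula finishes the proof.
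\end{proof}

For $\zeta\in H^{d+2}(F,\Z/2)$, let $Y(\zeta)$ be the set of orderings at whose real closure $\zeta$ is non-zero. It is open and closed in the space of orderings. A set of orderings is {\it basic} if it has the form $\{b_1>0,\dots,b_m>0\}$. If $\zeta$ is a symbol, then $Y(\zeta)$ is the basic set where all its slots are negative.

We use three results of Br\"ocker (cf.\ \cite[Chapters IV and VI]{ABR}). An open and closed set is basic if and only if it meets no four-element fan in exactly three points. Every fan is compatible with a valuation on whose residue field it induces at most two orderings. If all fans have at most $2^m$ elements, with $m\geq1$, then $m$ inequalities suffice for every basic set. Real valuations of $F$ have rational rank at most $d$, so we may take $m=d+1$.

\begin{theorem}\label{real}
Suppose that $4\nmid n$. An element $\zeta\in H^{d+2}(F,\Z/n(d+2))$ which is a symbol over the henselization at every non-trivial real valuation is a symbol over $F$.
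\end{theorem}

\begin{proof}
By (\ref{common}) we may assume that $n=2$ and that $Y=Y(\zeta)$ is not empty. A four-element fan is compatible with a non-trivial real valuation. The hypothesis shows that it does not meet $Y$ in exactly three points. So
$$Y=\{b_0>0,\dots,b_d>0\}.$$
Let $\Sigma$ be the support of $\zeta$, and take $a_0,\dots,a_d$ and $N$ as in (\ref{primitive}). We shall change the $b_i$ so that $w(b_i)=w(a_i)$ for all $w\in\Sigma$ and all $i$.

This will prove the theorem. Indeed, put $\alpha=(-b_0)\cdots(-b_d)$. Then $\zeta-\alpha\cdot(-1)$ is indefinite. If $\inv_w\zeta=0$, take $c_w=-1$. Otherwise $w\in\Sigma$, and we take $c_w=-\varepsilon$, where $\varepsilon\in\hat F_w$ is a unit, unramified over $\Q_p$, whose square root generates the unramified quadratic extension. By (\ref{inv}) and (\ref{divisibility}), $\zeta-\alpha\cdot(-1)=\alpha\cdot(f)$. So $\zeta=\alpha\cdot(-f)$.

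Suppose that $b_0,\dots,b_{i-1}$ have the required values. Let $\BB\simeq\F_2^{d+1}$ be the group of subsets of $\{0,\dots,d\}$, and $\BB_0$ the subgroup of subsets of $\{0,\dots,i-1\}$. Put $b_J=\prod_{j\in J}b_j$. Let $\CC$ be the set of non-zero sums $\sum_{J\notin\BB_0}s_Jb_J$, where the $s_J$ are sums of squares.

Any $b\in\CC$ can be taken as $b_i$, after changing $b_{i+1},\dots,b_d$. This follows by the usual induction for Pfister forms, on $d-i$. Write $b=b'+b_db''$, where $b'$ and $b''$ do not involve $b_d$. If $b'\neq0$, make it the $i$-th entry by induction. If $b''\neq0$, replace $b_d$ by $b_db''$. If both are non-zero, use $\{x>0,\,x'>0\}=\{x+x'>0,\,xx'>0\}$. So it suffices to find an element of $a_i^{-1}\CC$ which is a unit at all points of $\Sigma$.

We reduce this to a single point. Choose a monic $P\in\Z[X]$ of degree at least $2$ with no root in $F$ or in any $\kappa(w)$, $w\in\Sigma$. Replacing $c\in a_i^{-1}\CC$ by $c/P(c)^2$ makes it integral on $\Sigma$, and does not change the set where it is a unit. Let $h$ be a common multiple of the orders of the groups $\kappa(w)^*$. For integral $c,c'\in a_i^{-1}\CC$, the element $c+(1-c^h)^2c'$ is a unit wherever $c$ or $c'$ is. By compactness it is enough to fix $w\in\Sigma$ and find an element of $\CC$ of value $w(a_i)$.

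Let $y$ be the finest coarsening of $w$ which is compatible with an ordering in $Y$. It may be trivial, and $y\neq w$. Let $\rho$ be the rank of the free group $\Gamma_y$ and $\kappa=\kappa(y)$. The $y(a_j)$ generate $\Gamma_y$, and $y(a_d)=0$ by (\ref{primitive})(2). We claim that
$$\delta:\BB\to\Gamma_y/2,\qquad J\mapsto y(b_J),$$
is surjective.

Suppose not. Then $y$ is non-trivial, so $\zeta$ is a symbol over the henselization at $y$. Twist an ordering in $Y$ compatible with $y$ by a non-trivial character of $\Gamma_y/2$ which kills $\delta(\BB)$. The new ordering also lies in $Y$. All slots of the symbol are negative at both orderings, so their values span a subspace of dimension at most $\rho-1$. Hence over this henselization $\zeta$ is a sum of symbols with at least $d+3-\rho$ unit slots. Now $\kappa$ has transcendence degree at most $d-\rho$. Its henselization at the valuation induced by $w$ has no orderings, and so has cohomological dimension at most $d+2-\rho$. Therefore $\zeta$ vanishes over the henselization of $F$ at $w$. It then vanishes after adjoining a root of an irreducible monic polynomial which is integral at $w$ and has a simple root in $\kappa(w)$. These conditions on $w$ are open. So $\zeta$ vanishes over the henselizations at all nearby valuations, contrary to $w\in\Sigma$. This proves the claim.

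Let $\KK=\ker\delta$. For $c\in F^*$ with $y(c)\in2\Gamma_y$, write $\bar c\in\kappa^*/\kappa^{*2}$ for the residue of a unit in its square class. Then $\psi=\langle\bar b_J\rangle_{J\in\KK}$ is a Pfister form. Let $y'$ be the coarsening of $w$ next finer than $y$, and $\hat\kappa$ the completion of $\kappa$ at the induced rank one valuation. An ordering of $\hat\kappa$ at which $\psi$ is positive definite would lift, by the Baer--Krull theorem, to an ordering in $Y$ compatible with $y'$. So there is none. By Pfister's local global principle, a multiple $m\times\psi$ is hyperbolic over $\hat\kappa$.

Suppose that $i<d$. The set $\KK'=\delta^{-1}(y(a_i))$ is a coset of $\KK$. If it meets $\BB_0$, then $(\Gamma_y/2)/\delta(\BB_0)$ is spanned by $y(a_{i+1}),\dots,y(a_{d-1})$. As $\BB/\BB_0$ has dimension $d+1-i$, we then have $[\KK:\KK\cap\BB_0]\geq4$. In any case more than half of $\KK'$ lies outside $\BB_0$. The form $\langle\overline{b_J/a_i}\rangle_{J\in\KK'}$ is similar to $\psi$. Hence
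$$m\times\langle\overline{b_J/a_i}\rangle_{J\in\KK'\setminus\BB_0}$$
is isotropic over $\hat\kappa$ and represents $1$. Over $\kappa$ it represents an element close to $1$. Lifting, we get an element of $a_i^{-1}\CC$ with residue $1$ at $y'$. It is a unit at $w$.

Suppose that $i=d$. Then $\delta(\BB_0)=\Gamma_y/2$, so $[\KK:\KK\cap\BB_0]=2$. Over $\hat\kappa$ we have
$$m\times\langle\bar b_J\rangle_{J\in\KK\setminus\BB_0}\simeq m\times\langle-\bar b_J\rangle_{J\in\KK\cap\BB_0},$$
and this form represents $-1$. As before, $\CC$ contains a unit at $w$. Multiply it by
$$\tfrac14(a_d+1)^2+\tfrac14(4N^2-1)(a_d-1)^2=a_d+N^2(a_d-1)^2.$$
This is a sum of squares, and its value is $w(a_d)$ by (\ref{primitive})(2).
\end{proof}

\section{Applications}

We keep the field $F$ of the previous section and turn to symbol lengths.

\begin{cor}\label{nonreal}
If $F$ has no orderings, then for every $n$ each element of $H^{d+2}(F,\Z/n(d+2))$ is a sum of two symbols.
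\end{cor}

\begin{proof}
By (\ref{common}) we may assume that $n$ is a power of $2$. The class is a symbol modulo $2$. By the norm residue theorem it is therefore a symbol plus $2\zeta'$ for some $\zeta'$. By (\ref{common}), $2\zeta'$ is a symbol.
\end{proof}

Let $d=1$, and let $x$ be a closed point of the smooth projective curve with function field $F$. Each real place of $\kappa(x)$ lifts to two orderings of $F$, which we call its {\it sides}.

\begin{cor}\label{curves}
Let $F$ be the function field of a curve over a number field and $\zeta\in H^3(F,\Z/2)$. Then $\zeta$ fails to be a symbol if and only if it is ramified at a closed point having a real place with both sides in $Y(\zeta)$. In every case $\zeta$ is a sum of two symbols.
\end{cor}

\begin{proof}
If a symbol is non-zero on both sides of a real place of $x$, then all its slots have even order at $x$, so it is unramified there.

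Conversely, every non-trivial real valuation is given by a closed point $x$. Over its henselization write $\zeta=\zeta_0+\beta\cdot(t)$, where $t$ is a parameter and $\zeta_0$, $\beta$ come from the number field $\kappa(x)$. The class $\beta$ is a symbol, and $\zeta_0$ is determined by its real localizations. If $\beta=0$, then $\zeta_0=(-1)(-1)(u)$ by weak approximation. If no real place of $x$ has both sides in $Y(\zeta)$, then $\beta$ is non-zero at each real place where $\zeta_0$ is. In that case $\zeta_0=\beta\cdot(u)$ and $\zeta=\beta\cdot(ut)$. Now apply (\ref{real}).

For the last assertion, choose $g\in F^*$ which is a unit at the ramification points of $\zeta$, and is negative at exactly those of their real places which have both sides in $Y(\zeta)$. Then $\zeta+(-1)(-1)(g)$ satisfies the criterion at these points. At its other ramification points $g$ has odd order and $\zeta$ is unramified. So there it is non-zero on exactly one side of each real place.
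\end{proof}

\begin{cor}\label{length}
If $F$ is formally real, then the symbol length $m$ of $H^{d+2}(F,\Z/2)$ satisfies
$$\frac{2^d}{\log_2(2^d+1)}\leq m\leq2^{d+1}.$$
For $d=1$ we have $m=2$.
\end{cor}

\begin{proof}
Every basic set is $Y(\zeta)$ for a symbol $\zeta$. So every open and closed set is $Y(\zeta)$ for some class $\zeta$.

A smooth variety with function field $F$ has closed points with arbitrarily many real places. To see this, choose a finite \'etale map from an open subset to an open subset of $\mathbb A^d_\Q$. The image of the real points contains a box. This box contains all conjugates of totally real points of arbitrarily large degree, and we look above these points.

Take a closed point with at least $2^{2^d}$ real places, and the lexicographic valuation given by local parameters there. The orderings compatible with it form one copy of $\F_2^d$ for each real place. Choose $\zeta$ such that every subset of $\F_2^d$ occurs as the intersection of $Y(\zeta)$ with one of the copies. A given basic set meets each copy either in the empty set or in a coset of one fixed subspace. This leaves at most $2^d+1$ possibilities. Hence $(2^d+1)^m\geq2^{2^d}$. For $d=1$ this gives $m=2$, by (\ref{curves}).

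For the upper bound it suffices, by (\ref{common}), to partition any open and closed set $Y$ into $2^{d+1}-1$ basic sets. Let $Y$ be defined by sign conditions on $u_1,\dots,u_t$. An {\it atom} is a set of orderings on which all $u_i$ have prescribed signs. Choose a smooth projective model $X$ over $\Q$ on which the divisors of the $u_i$ have strict normal crossings. Let $c$ be the continuous map which sends an ordering to its centre in $X(\R)$. Each point of $X(\R)$ lies in $c(A)$ for exactly $2^j$ atoms $A$, for some $j\leq d$. By the Stone--Weierstrass theorem, elements of $F$ regular on $X(\R)$ can be given any prescribed signs on disjoint compact subsets.

Let $\Omega$ be a basic set such that each point of $c(\Omega)$ lies in at most $2^j$ of the $c(A)$. For a set $J$ of $2^j$ atoms put $Z_J=c(\Omega)\cap\bigcap_{A\in J}c(A)$. These sets are compact and disjoint. Choose disjoint compact neighbourhoods $W_J$ with $W_J\cap c(A)=\emptyset$ for $A\notin J$. Choose $h\in F$ negative on the $Z_J$ and positive outside the interiors of the $W_J$.

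Select at most one atom $A_J\in J$ for each $J$. The union of the sets $\Omega\cap\{h<0\}\cap c^{-1}(W_J)\cap A_J$ is basic. Indeed, it is cut out of $\Omega\cap\{h<0\}$ by inequalities $g_0>0$ and $g_iu_i>0$, where the $g_i$ have suitable constant signs on each $W_J$. So $Y\cap\Omega\cap\{h<0\}$ is a disjoint union of $2^j$ basic sets. The basic set $\Omega\cap\{h>0\}$ satisfies the hypothesis with $j-1$ in place of $j$, and is empty if $j=0$. Starting with all orderings and $j=d$, we obtain $2^d+\dots+1$ basic sets.
\end{proof}

\end{document}
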